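\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\trace}{trace}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sy}{\mathcal{S}_n}
\newcommand{\ep}{\varepsilon}
\newcommand{\Pucci}{\mathcal{P}^+_{\lambda,\Lambda}}
\newcommand{\pucci}{\mathcal{P}^-_{\lambda,\Lambda}}

\begin{document}
\title[Liouville theorems for fully nonlinear equations]{Sharp Liouville theorems for entire solutions of fully nonlinear Emden--Fowler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Liouville theorem of Gidas and Spruck to fully nonlinear equations
\[
F(D^2u)=u^p\quad\mbox{in }\R^n,\qquad p>1.
\]
When $F$ is one of Pucci's operators, a positive solution exists if and only if $p$ is at least the critical exponent found by Felmer and Quaas for radial solutions, and at this exponent every positive solution is radial about some point. No bound or decay is assumed. For an arbitrary uniformly elliptic, positively homogeneous $F$, we prove nonexistence below the Sobolev exponent of an effective dimension, and this bound is optimal for each value of that dimension. We also exhibit a rotationally invariant $F$ for which there are positive solutions but no radial ones. The proofs rest on a gradient bound obtained from the maximum principle by doubling the variables.
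\end{abstract}

\maketitle

\section{Introduction and main results}

For $n\ge3$, the Emden--Fowler equation $-\Delta u=u^p$ in $\R^n$ has two critical exponents. Positive supersolutions exist precisely when $p>n/(n-2)$. Positive solutions exist precisely when $p\ge(n+2)/(n-2)$, by the theorem of Gidas and Spruck \cite{GS}, and in the case of equality they are all radial, by the theorem of Caffarelli, Gidas and Spruck \cite{CGS}. This paper is about the second exponent for the equation
\begin{equation}\label{model}
F(D^2u)=u^p,\qquad p>1,
\end{equation}
in dimension $n\ge2$. Solutions are understood in the viscosity sense, and $F$ is an \emph{Isaacs operator}, which means that
\begin{itemize}
\item[(H1)] there are $0<\lambda\le\Lambda$ such that $\lambda\trace N\le F(M-N)-F(M)\le\Lambda\trace N$ for all symmetric matrices $M,N$ with $N\ge0$;
\item[(H2)] $F(tM)=tF(M)$ for all $t\ge0$.
\end{itemize}
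Equation \eqref{model} is preserved by the dilations
\[
u_\sigma(x):=\sigma^{\beta}u(\sigma x),\qquad\beta:=\frac{2}{p-1}.
\]

The analogue of the first exponent is known. The operator $F$ has a fundamental solution with a \emph{scaling exponent} $\alpha^*(F)$, equal to $n-2$ for the Laplacian \cite{ASS}. Armstrong and Sirakov proved the following result, which for Pucci's operators in the whole space is due to Cutr\`i and Leoni \cite{CL}.

\begin{thm}[\cite{AS}]\label{thmAS}
If $\alpha^*(F)\le\beta$, then \eqref{model} has no positive supersolution in any exterior domain. If $\alpha^*(F)>\beta$, it has a positive supersolution in $\R^n$.
\end{thm}

More general right-hand sides were treated in \cite{AS2,AGQ}. Since these are results on supersolutions, they cannot go beyond the range $\alpha^*(F)\le\beta$, and it was asked in \cite{AS} whether the theorem of Gidas and Spruck has a fully nonlinear version.

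For the Pucci operators $\mathcal P^\pm_{\lambda,\Lambda}$ (see Section~\ref{prelim}) the radial case was settled by Felmer and Quaas \cite{FQ} when $n\ge3$, and by Pacella and Stolnicki \cite{PS} when $n=2$; another proof is in \cite{MNP}. Here $\alpha^*(\Pucci)=\frac\Lambda\lambda(n-1)-1$ and $\alpha^*(\pucci)=\frac\lambda\Lambda(n-1)-1$. If $\alpha^*(F)\le0$, then Theorem~\ref{thmAS} excludes positive solutions for every $p$.

\begin{thm}[\cite{FQ,PS}]\label{thmFQ}
Let $F$ be a Pucci operator with $\alpha:=\alpha^*(F)>0$. There is a finite exponent $p^*(F)>(\alpha+2)/\alpha$ such that \eqref{model} has a positive radial solution in $\R^n$ if and only if $p\ge p^*(F)$. For $p=p^*(F)$, the radial solution $U$ with $U(0)=1$ satisfies $|x|^\alpha U(x)\to c_0\in(0,\infty)$ as $|x|\to\infty$.
\end{thm}

No formula for $p^*(F)$ is known when $\lambda<\Lambda$. Our main result removes the assumption of radial symmetry.

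\begin{thm}\label{thmPucci}
Let $F$ be a Pucci operator with $\alpha:=\alpha^*(F)>0$.
\begin{enumerate}
\item[(i)] If $1<p<p^*(F)$, then \eqref{model} has no positive solution in $\R^n$.
\item[(ii)] If $p=p^*(F)$, then the positive solutions of \eqref{model} in $\R^n$ are exactly the functions $\sigma^\beta U(\sigma(x-x_0))$, with $\sigma>0$ and $x_0\in\R^n$. Moreover, there is $C=C(n,\lambda,\Lambda)$ such that every positive solution in $B_{2R}$ satisfies
\begin{equation}\label{schoen}
\Big(\sup_{B_R}u\Big)^{\alpha/\beta-1}\inf_{B_{2R}}u\le CR^{-\alpha}.
\end{equation}
\end{enumerate}
\end{thm}

Thus positive entire solutions exist if and only if $p\ge p^*(F)$. For the Laplacian we recover the theorems of \cite{GS,CGS}, and \eqref{schoen} is Schoen's Harnack inequality (see \cite{LZ}). The nonradial problem is recorded as open in \cite{MNP}. To our knowledge, the range of Theorem~\ref{thmAS} had been enlarged only by the nonexplicit amounts that compactness arguments provide, and recent applications such as \cite{RMV} still rely on \cite{CL}.

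We turn to general operators. Let $\mathcal A$ be a compact set of positive definite matrices such that
\begin{equation}\label{coef}
F(M)-F(M')\le\max_{A\in\mathcal A}\big[-\trace(A(M-M'))\big]\quad\mbox{for all }M,M'.
\end{equation}
This holds if $F$ is a sup-inf or an inf-sup of the linear operators $-\trace(A\,\cdot)$ with $A\in\mathcal A$. Denote by $\mu_1(M)\le\dots\le\mu_n(M)$ the eigenvalues of $M$, and let $d\le\bar d$ be numbers such that
\begin{equation}\label{dims}
\trace A\le d\,\mu_1(A)\quad\mbox{and}\quad\trace A\le\bar d\,\mu_1(A')\qquad\mbox{for all }A,A'\in\mathcal A.
\end{equation}
They play the role of dimensions, and we may always take $d=\bar d$.

\begin{thm}\label{thmIsaacs}
Let $F$ be an Isaacs operator satisfying \eqref{coef} and \eqref{dims}. Then \eqref{model} has no positive solution in $\R^n$ if $p>1$ and
\begin{equation}\label{range}
(d-2)\,p<d+2-\frac{\bar d-d}{\bar d-1}.
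\end{equation}
In particular, there is none if $(\bar d-2)p<\bar d+2$. This last condition is optimal: for each $\bar d\ge n$ with $\bar d>2$ there is such an operator for which \eqref{model} has a positive solution in $\R^n$ whenever $p\ge(\bar d+2)/(\bar d-2)$.
\end{thm}

Under (H1) alone we can take $d=1+(n-1)\Lambda/\lambda$ and $\bar d=n\Lambda/\lambda$. If $d>2$, the range \eqref{range} then becomes
\begin{equation}\label{rangeH1}
p<\frac{1}{d-2}\Big(d+2-\frac{\Lambda-\lambda}{n\Lambda-\lambda}\Big).
\end{equation}
The range that Theorem~\ref{thmAS} gives for the whole class is $p\le d/(d-2)$, and our example shows that nonexistence fails in this class at $p=(d+2)/(d-2)$. The numerator in \eqref{rangeH1} is therefore within $1/n$ of the best possible.

One might expect Theorem~\ref{thmPucci}(i) to hold for every operator that is \emph{rotationally invariant}, that is, depends only on the eigenvalues. This is false.

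\begin{thm}\label{thmBreak}
For each $n\ge3$ there are a rotationally invariant Isaacs operator $F$ and an exponent $p>1$ such that \eqref{model} has a bounded positive solution in $\R^n$, but no positive radial solution in $\R^n$.
\end{thm}

Two questions are left open. We do not know whether the term $(\Lambda-\lambda)/(n\Lambda-\lambda)$ can be removed from \eqref{rangeH1}, nor whether, for every Isaacs operator, the exponents admitting a positive entire solution form an interval.

Section~\ref{prelim} collects the standard facts that we use. Section~\ref{proofs} explains the method and contains the proofs.

\section{Notation and some facts about viscosity solutions}\label{prelim}

We write $B_R(x)$ for an open ball, $B_R=B_R(0)$, and $\Sy$ for the symmetric $n$-by-$n$ matrices. With the sign convention of \cite{AS}, the Pucci operators are
\[
\Pucci(M)=\max_{\lambda I\le A\le\Lambda I}[-\trace(AM)],\qquad\pucci(M)=\min_{\lambda I\le A\le\Lambda I}[-\trace(AM)].
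\]
In the notation of \cite{CC,FQ} they are $-\mathcal M^-$ and $-\mathcal M^+$, respectively. Hypothesis (H1) says that $F(M)-F(M')\le\Pucci(M-M')$; in particular $F$ is nonincreasing. We refer to \cite{CC,CIL} for viscosity solutions and for the following results.

\begin{itemize}
\item \emph{Maximum principles.} If $F(D^2u)\ge f$ and $F(D^2v)\le g$, with $f,g$ continuous, then $\Pucci(D^2(u-v))\ge f-g$. If $\Pucci(D^2w)\ge0$ in a domain, then $w$ is constant or does not attain its infimum there. If also $\pucci(D^2w)\le0$ and $w\ge0$, then $w$ satisfies the Harnack inequality.

\item \emph{Interior estimates} \cite[Chapters 4--8]{CC}. Solutions of $F(D^2u)=f$ satisfy interior $C^{1,\gamma}$ estimates in terms of $\sup|u|$ and $\sup|f|$, and are stable under locally uniform convergence. If $F$ is a Pucci operator and $f=0$, they satisfy interior $C^{2,\gamma}$ estimates.

\item \emph{The theorem of sums} \cite[Theorem 3.2]{CIL}. Suppose that $v$ is continuous and $v(y)-v(x)-|y-x|$ has an interior local maximum at a pair $x\ne y$. Set $e=(y-x)/|y-x|$ and $\Pi=I-e\otimes e$. For each $0<\ell<|y-x|$ there are $X,Y\in\Sy$ such that $(e,X)$ lies in the closed subjet of $v$ at $x$, $(e,Y)$ lies in the closed superjet of $v$ at $y$, and
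\begin{equation}\label{sums}
Y\zeta\cdot\zeta-X\xi\cdot\xi\le\ell^{-1}|\Pi(\zeta-\xi)|^2\quad\mbox{for all }\xi,\zeta\in\R^n.
\end{equation}
\end{itemize}

We also use a classical fact \cite{Fo}. For real $d>2$, the solution of $W''+\frac{d-1}{r}W'+W^p=0$ with $W(0)>0$ and $W'(0)=0$ stays positive if and only if $p\ge(d+2)/(d-2)$.

\section{Discussion and proofs}\label{proofs}

\subsection{Discussion and a general gradient bound}

The proofs in \cite{GS,CGS} use integral identities or the Kelvin transform, neither of which is available for \eqref{model}. Instead we compare the gradient of a solution $u$ with that of a radial solution $U$ \emph{at the same height}. Suppose that $\max u=u(0)=U(0)$. If $U^{-1}\circ u$ is $1$-Lipschitz, then $u\ge U$, and the strong maximum principle forces $u\equiv U$. This is absurd if $U$ has a zero, and gives the classification if it does not. We obtain the Lipschitz bound by sliding the dilations of a slightly perturbed profile. The property that the profile needs is the following.

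\begin{defn}\label{defbar}
A function $V\in C^2([s_0,s_1])$ with $V'<0$ on $[s_0,s_1]$ and $V(s_1)=0$ is a \emph{barrier} if, for some $\ep\in(0,1)$, there are no numbers $s_0\le s<t\le s_1$, unit vector $e$ and matrices $X,Y\in\Sy$ with $Xe=Ye=0$ such that
\begin{gather}
Y\zeta\cdot\zeta-X\xi\cdot\xi\le\ell^{-1}|\zeta-\xi|^2\quad\mbox{for all }\xi,\zeta\perp e,\qquad\ell:=(1-\ep)(t-s),\label{B1}\\
F\big(V''(s)\,e\otimes e+V'(s)X\big)\le V(s)^p,\qquad F\big(V''(t)\,e\otimes e+V'(t)Y\big)\ge V(t)^p.\label{B2}
\end{gather}
\end{defn}

If $V$ is a barrier, so is $V_\sigma(s)=\sigma^\beta V(\sigma s)$, with the same $\ep$. For a decreasing profile $V$ we write $\psi_V:=-V'\circ V^{-1}$, so that $\psi_{V_\sigma}(z)=\sigma^{\beta+1}\psi_V(\sigma^{-\beta}z)$.

\begin{prop}\label{grad}
Let $F$ be an Isaacs operator and $V$ a barrier. Let $\Omega$ be $\R^n$ or a closed ball, and let $u$ solve \eqref{model} in a neighborhood of $\Omega$, with $0<u\le V(s_0)$ in $\Omega$. If $\Omega$ is a ball, assume that for some $\bar\sigma\ge1$,
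\begin{equation}\label{bdry}
|Du|\le\psi_{V_{\bar\sigma}}(u)\ \mbox{ in }\Omega,\qquad|Du|<\psi_{V_\sigma}(u)\ \mbox{ on }\partial\Omega\ \mbox{ for all }\sigma\in[1,\bar\sigma].
\end{equation}
Then $|Du|\le\psi_V(u)$ in $\Omega$.
\end{prop}

Height-dependent gradient bounds go back to Modica \cite{Mo}. The closest antecedent of Proposition~\ref{grad} is the work of Andrews and Xiong \cite{AX}, who use two-point functions to compare solutions of quasilinear equations with symmetric solutions on model spaces. For the Laplacian, a pointwise proof of the Gidas--Spruck theorem was given by Lu \cite{Lu}; see also \cite{WYZ} for sharp gradient bounds for quasilinear equations. To handle unbounded solutions at the critical exponent we adapt Schoen's blow-up analysis \cite{Sc}, with Proposition~\ref{grad} in place of the Pohozaev identity. A passage from a classification of bounded solutions to a Harnack inequality, and then to an unrestricted classification, was recently carried out for the critical $p$-Laplace equation by Zhang \cite{Zh}.

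Call a solution of \eqref{model} in $\R^n$ \emph{normalized} if $0<u\le u(0)=1$. The next lemma is a form of the doubling argument of \cite{PQS}. It shows that our nonexistence results also give universal interior bounds.

\begin{lem}\label{normal}
If \eqref{model} has no normalized solution, then there is $C$ such that $u(0)\le CR^{-\beta}$ for every positive solution in $B_R$. In particular, there is no positive solution in $\R^n$.
\end{lem}

\begin{proof}
Otherwise, by scaling, there are positive solutions $u_k$ in $B_2$ with $u_k(0)\to\infty$. Let $x_k$ maximize $(1-|x|)^\beta u_k(x)$ over $\bar B_1$, and put $M_k=u_k(x_k)$ and $T_k=(1-|x_k|)M_k^{1/\beta}$. Then $T_k\to\infty$. The solutions $M_k^{-1}u_k(x_k+M_k^{-1/\beta}y)$ equal $1$ at $y=0$ and are at most $(1-|y|/T_k)^{-\beta}$ in $B_{T_k}$. A subsequence converges to a normalized solution.
\end{proof}

\subsection{Proof of Proposition \ref{grad}}

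If $\Omega=\R^n$, then $Du$ is bounded while $\min\psi_{V_\sigma}\to\infty$ as $\sigma\to\infty$, so \eqref{bdry} holds for some $\bar\sigma$ in this case too. The function
\[
K(\sigma):=\sup_\Omega\frac{|Du|}{\psi_{V_\sigma}(u)}
\]
is continuous on $[1,\bar\sigma]$, and $K(\bar\sigma)\le1$. Suppose that $K(1)>1$. We can then fix $\sigma\in(1,\bar\sigma)$ with $1<K:=K(\sigma)<1/(1-\ep)$. Put $W=V_\sigma$ and $v=W^{-1}\circ u$. The function $v$ is bounded and $\sup|Dv|=K$. Since $\Omega$ is convex, $v$ is $K$-Lipschitz and
\[
Z(x,y):=v(y)-v(x)-|y-x|
\]
has a positive supremum on $\Omega\times\Omega$.

We may assume that the supremum is attained at an interior pair $(x,y)$. If $\Omega$ is a ball, then $|Dv|<1$ on $\partial\Omega$, so moving a boundary point toward the other point of the pair increases $Z$. If $\Omega=\R^n$, then $|y_k-x_k|$ is bounded along a maximizing sequence, and we replace $u$ by a limit of the translates $u(x_k+\cdot)$. The new $v$ is still $K$-Lipschitz, and the new $u$ is nonconstant, hence positive.

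Set $s=v(x)$ and $t=v(y)$. Then $x\ne y$ and $0<t-s\le K|y-x|$, so that $\ell:=(1-\ep)(t-s)<|y-x|$. Let $e,X,Y$ be given by the theorem of sums. Since $u=W(v)$ and $W'<0$, the matrix $W''(s)e\otimes e+W'(s)X$ belongs to the closed superjet of $u$ at $x$, and $W''(t)e\otimes e+W'(t)Y$ to the closed subjet at $y$. The equation gives \eqref{B2} for $W$.

Finally, define $\tilde X,\tilde Y\in\Sy$ by
\[
\tilde X\xi\cdot\xi=\inf_{\tau\in\R}X(\xi+\tau e)\cdot(\xi+\tau e),\qquad\tilde Y\zeta\cdot\zeta=\sup_{\tau\in\R}Y(\zeta+\tau e)\cdot(\zeta+\tau e).
\]
By \eqref{sums} these expressions are finite, so they are quadratic forms, and they satisfy \eqref{B1}. Also $\tilde Xe=\tilde Ye=0$, $\tilde X\le X$ and $\tilde Y\ge Y$. As $W'<0$ and $F$ is nonincreasing, \eqref{B2} remains true for $\tilde X,\tilde Y$. This contradicts the fact that $W$ is a barrier. \qed

\subsection{Proof of Theorem \ref{thmPucci}(i)}

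In this subsection and the next, $F$ is a Pucci operator and $p\le p^*(F)$. A positive factor in front of $F$ is removed by a change of scale in $x$, so we may assume that
\[
F(M)=-\sum_{i=1}^n\theta(\mu_i(M)),\qquad\theta(t):=\begin{cases}\omega t,&t\ge0,\\ t,&t\le0,\end{cases}
\]
where $\omega>0$. Then $\alpha=(n-1)/\omega-1$. Decreasing radial solutions satisfy the case $\ep=0$ of
\begin{equation}\label{ode}
\theta(V'')+\frac{n-1}{(1-2\ep)r}\,V'+|V|^{p-1}V=0.
\end{equation}

\begin{lem}\label{isbarrier}
Let $0<\ep<1/2$ and $s_0>0$. A solution of \eqref{ode} on $[s_0,s_1]$ with $V'<0$ and $V(s_1)=0$ is a barrier.
\end{lem}

\begin{proof}
Suppose that \eqref{B1} and \eqref{B2} hold with this $\ep$. Let $k_i$ and $k_i'$, $1\le i\le n-1$, be the ordered eigenvalues of $X$ and $Y$ on $e^\perp$. Put $\vartheta(k)=-\theta(-k)$, which is increasing and equals $k$ for $k\ge0$. With $a=(1-2\ep)s$ and $b=(1-2\ep)t$, the inequalities \eqref{B2} and the equation \eqref{ode} give
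\begin{equation}\label{curv}
\sum_i\vartheta(k_i)\le\frac{n-1}{a},\qquad\sum_i\vartheta(k_i')\ge\frac{n-1}{b}.
\end{equation}
Let $\tau=1+\ell/a$. Choosing $\zeta=\xi$ and $\zeta=\tau\xi$ in \eqref{B1}, we find $k_i'\le k_i$ and $\tau^2k_i'\le k_i+\ell/a^2$. It follows that
\[
\tau^2\vartheta(k_i')\le\vartheta(k_i)+\ell/a^2.
\]
Indeed, if $k_i'>0$ then $k_i>0$ and this is the second inequality, while if $k_i'\le0$ then $\tau^2\vartheta(k_i')\le\vartheta(k_i')\le\vartheta(k_i)$. Summing and using \eqref{curv}, we get $\tau^2/b\le\tau/a$, that is, $b-a\ge\ell$. But $b-a=(1-2\ep)(t-s)<\ell$.
\end{proof}

Let $U(r)$ be the radial solution with $U(0)=1$ and $U'(0)=0$, and let $R_0\le\infty$ be its first zero. By Theorem~\ref{thmFQ}, $R_0<\infty$ if $p<p^*(F)$. If $p=p^*(F)$, then $R_0=\infty$ and $\alpha>\beta$, which means $\alpha(p-1)>2$. In this case the gradient estimate for $R^\alpha U(R|x|)$ and the equation show that, as $r\to\infty$,
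\begin{equation}\label{asym}
r^\alpha U\to c_0,\qquad r^{\alpha+1}U'\to-\alpha c_0,\qquad r^{\alpha+2}U''\to\alpha(\alpha+1)c_0.
\end{equation}

\begin{lem}\label{approx}
For large $j$ there are barriers $V_j$ on intervals $[1/j,s_j]$ such that $V_j(1/j)=1$ and $V_j\to U$ in $C^1_{\rm loc}(0,R_0)$.
\end{lem}

\begin{proof}
Let $W_j$ solve \eqref{ode} with $\ep=0$, $W_j(1/j)=1$ and $W_j'(1/j)=0$. A positive solution of \eqref{ode} has negative second derivative at each critical point. By this and uniqueness, $W_j'<0$ for $r>1/j$, up to and including the first zero. On this interval $W_j''\ge-1$, hence $|W_j'|\le r$ and $\theta(W_j'')\le n-1$. Extended by $1$ to $[0,1/j]$, the functions $W_j$ are thus precompact in $C^1([0,1])$, and every limit solves the same initial value problem as $U$. This problem has only one solution: the difference $y$ of two solutions satisfies $a(r)y''+(n-1)y'/r=O(|y|)$ with $a(r)$ between $1$ and $\omega$, whence $|y'(r)|\le Cr\max_{[0,r]}|y|$ and $y\equiv0$. By continuous dependence, $W_j\to U$ in $C^1_{\rm loc}(0,R_0)$.

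We claim that $W_j$ has a zero for large $j$. Granting this, let $V_j$ solve \eqref{ode} with $V_j(1/j)=1$, $V_j'(1/j)=-\ep$, and $\ep=\ep_j>0$ so small that $V_j$ has a first zero $s_j$ and is within $1/j$ of $W_j$ in $C^1$ up to the first zero of $W_j$. Then $V_j'<0$ on $[1/j,s_j]$, and Lemma~\ref{isbarrier} completes the proof.

If $R_0<\infty$, the claim follows from $U'(R_0)<0$ and continuous dependence. For $p=p^*(F)$ it is a variant of a result of \cite{GIL}, and we give a direct proof. Suppose that $W=W_j$ stays positive. As functions of $t=\log r$, the quantities $P=-rW'/W$ and $Q=r^2W^{p-1}$ satisfy
\begin{equation}\label{sys}
\dot P=g(P,Q):=P+P^2-\theta^{-1}\big((n-1)P-Q\big),\qquad\dot Q=\big(2-(p-1)P\big)Q.
\end{equation}
The function $g$ is strictly increasing and unbounded in $Q$, and $g(P,0)=P(P-\alpha)$ for $P\ge0$. Hence $P<\alpha$ for all time, since otherwise $P$ would blow up. By \eqref{asym}, the orbit $\mathcal O$ of $U$ runs from $(0,0)$ to $(\alpha,0)$ in the open quadrant. The orbit of $W$ starts at $(0,j^{-2})$ with $\dot P>0$, and is disjoint from $\mathcal O$.

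Let $[t_0,t_1)$ be the maximal initial interval on which $\dot P>0$. The corresponding arc of the orbit of $W$ is a graph over an interval $[0,P_1)$, and $\mathcal O$ stays below it as long as $P<P_1$. Suppose that $P_1<\alpha$. Then $\mathcal O$ first meets the line $P=P_1$ at a point $(P_1,Q_1)$ with $g(P_1,Q_1)\ge0$. Since $\dot P\to0$ along a sequence of times tending to $t_1$, the arc accumulates at a point $(P_1,Q_2)$ with $g(P_1,Q_2)=0$ and $Q_2\ge Q_1$. By monotonicity $Q_2=Q_1$. If $t_1<\infty$, the two orbits meet. If $t_1=\infty$, continuous dependence makes the orbit of $W$ follow $\mathcal O$ beyond $P=P_1$. Both are impossible.

Therefore $P\to\alpha$ as $t\to\infty$, and then $Q\to0$. Near $(\alpha,0)$ the system is smooth, and this point is a saddle with eigenvalues $\alpha$, along the $P$-axis, and $2-(p-1)\alpha<0$. Only one orbit in $\{Q>0\}$ converges to it, namely $\mathcal O$. This contradiction proves the claim.
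\end{proof}

\begin{lem}\label{rigid}
Let $\Omega$ be $\R^n$ or a closed ball, and let $0<u\le1$ solve \eqref{model} in $\Omega$, with $u(x_0)=1$ at an interior point. If $|Du|\le\psi_{V_j}(u)$ in $\Omega$ for all large $j$, then $u(x)=U(|x-x_0|)$ in $\Omega\cap B_{R_0}(x_0)$.
\end{lem}

\begin{proof}
The function $V_j^{-1}\circ u$ is $1$-Lipschitz and equals $1/j$ at $x_0$. Hence $u(x)\ge V_j(1/j+|x-x_0|)$ whenever the right side is defined. In the limit, $w:=u-U(|\cdot-x_0|)\ge0$ in $\Omega\cap B_{R_0}(x_0)$. Thus $\Pucci(D^2w)\ge u^p-U^p\ge0$ there, and $w(x_0)=0$. By the strong maximum principle $w\equiv0$.
\end{proof}

Proposition~\ref{grad} and Lemma~\ref{rigid} now show that
\begin{equation}\label{normU}
\mbox{every normalized solution equals }U(|x|)\mbox{ in }B_{R_0}.
\end{equation}
If $p<p^*(F)$, such a solution would vanish on $\partial B_{R_0}$. So there is none, and Theorem~\ref{thmPucci}(i) follows from Lemma~\ref{normal}. \qed

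\subsection{Proof of Theorem \ref{thmPucci}(ii)}

Now $p=p^*(F)$. We write $U$ also for $U(|x|)$, and put $\Phi(x)=|x|^{-\alpha}$, so that $F(D^2\Phi)=0$ away from the origin. By \eqref{normU}, solutions that attain their supremum are already classified. The remaining ones are ruled out by the following statement.

\begin{prop}\label{tail}
Let $u_k$ be positive solutions in $B_{L_k}$, with $L_k\to\infty$, $u_k(0)=1$ and $\sup u_k\to1$. If $R_k/L_k\to0$, then $u_k<2U$ in $\bar B_{R_k}$ for all large $k$.
\end{prop}

\begin{proof}
Otherwise, along a subsequence, there are $\rho_k\le R_k$ such that $u_k\le2U$ in $\bar B_{\rho_k}$, with equality at a point of $\partial B_{\rho_k}$. By \eqref{normU}, $u_k\to U$ locally uniformly, so $\rho_k\to\infty$. The functions $w_k(x):=c_0^{-1}\rho_k^\alpha u_k(\rho_kx)$ satisfy
\[
F(D^2w_k)=\epsilon_kw_k^p\quad\mbox{in }B_{L_k/\rho_k},\qquad\epsilon_k:=c_0^{p-1}\rho_k^{2-\alpha(p-1)}\to0.
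\]
They are locally bounded in $B_1\setminus\{0\}$, so a subsequence converges in $C^1_{\rm loc}(B_1\setminus\{0\})$ to a solution of $F(D^2w)=0$. Put $h=w-\Phi$.

\smallskip
\emph{Step 1. We have $0\le h\le2$.} Fix $\delta\in(0,1)$, and let
\[
S=(1+\delta)c_0\Phi+2^p(U-c_0\Phi).
\]
By \eqref{asym}, there is $R$ such that $(1-\delta)c_0\Phi<U<S$ for $r\ge R$, and $U$ and $S$ are decreasing and convex functions of $r$ there. On such radial functions $F$ acts linearly, so $F(D^2S)=2^pU^p\ge u_k^p$ for $R<|x|<\rho_k$. For large $k$ we have $(1-\delta)c_0\Phi<u_k<S$ on $\partial B_R$, and the maximum principle gives
\begin{align*}
u_k&\ge(1-\delta)c_0\big(\Phi-(L_k/2)^{-\alpha}\big)&&\mbox{in }B_{L_k/2}\setminus B_R,\\
u_k&\le S+2U(\rho_k)&&\mbox{in }B_{\rho_k}\setminus B_R.
\end{align*}
Since $\rho_k/L_k\to0$, we obtain $(1-\delta)\Phi\le w\le(1+\delta)\Phi+2$. Let $\delta\to0$.

\smallskip
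\emph{Step 2. We have $h\not\equiv0$.} There are $y_k\in\partial B_1$ with $w_k(y_k)\to2$, and we may assume that $y_k\to y$. It suffices to show that the $w_k$ are uniformly bounded near $y$. Indeed, they are then equicontinuous near $y$, and so $h(x)\to1$ as $x\to y$.

If they are not, then $w_k(z_k)\to\infty$ along a subsequence, for some $z_k\to y$. Put $r_k=w_k(z_k)^{-1/(2\alpha)}$, and let $x_k$ maximize $(r_k-|x-z_k|)^\alpha w_k(x)$ over $\bar B_{r_k}(z_k)$. Set $M_k=w_k(x_k)$ and $\ell_k=M_k^{-1/\alpha}$. Then $x_k\to y$ and $(r_k-|x_k-z_k|)/\ell_k\to\infty$, so $w_k\le2M_k$ in $B_{2\ell_k}(x_k)$ for large $k$. Since $u_k$ is uniformly bounded, $M_k\le C\rho_k^\alpha$, and hence
\[
\ell_k^2\,\epsilon_kM_k^{p-1}=\epsilon_kM_k^{p-1-2/\alpha}\le C.
\]
The interior estimate for $M_k^{-1}w_k(x_k+\ell_k\,\cdot)$ therefore gives $w_k\ge M_k/2$ in $B_{c\ell_k}(x_k)$, with $c>0$ independent of $k$. By the maximum principle, with $T_k=L_k/(2\rho_k)\to\infty$,
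\[
w_k(x)\ge\tfrac12c^\alpha\big(|x-x_k|^{-\alpha}-T_k^{-\alpha}\big)\quad\mbox{for }c\ell_k\le|x-x_k|\le T_k.
\]
Thus $w\ge\frac12c^\alpha|x-y|^{-\alpha}$ in $B_1\setminus\{0\}$, contrary to Step 1.

\smallskip
\emph{Step 3. As $x\to0$, we have $h(x)\to h_0>0$ and $|x||Dh(x)|\to0$.} The function $h$ satisfies $\pucci(D^2h)\le0\le\Pucci(D^2h)$, so it is positive. Let $m(r)=\min_{\partial B_r}h$. Comparing $w$ with $(1-\delta)\Phi+m(r)$ and letting $\delta\to0$, we see that $h\ge m(r)$ in $B_r\setminus\{0\}$. Hence $m(r)$ increases to some $h_0\in(0,2]$ as $r$ decreases to $0$. The Harnack inequality for $h-m(2r)$ gives
\[
\max_{\partial B_r}h-m(2r)\le C\big(m(r)-m(2r)\big)\to0,
\]
so $h\to h_0$.

Next, $r^\alpha w(rx)\to\Phi(x)$ locally uniformly in $\R^n\setminus\{0\}$ as $r\to0$. By the $C^{2,\gamma}$ estimates, the Hessians converge too and are uniformly H\"older continuous on compact sets. The matrix $D^2\Phi$ is nonsingular, and $F$ is smooth on the set of nonsingular matrices. Subtracting the two equations, we find that for small $r$ the function $h(rx)-h_0$ solves a linear uniformly elliptic equation $a^r_{ij}(x)\partial_{ij}(\cdot)=0$ in $B_2\setminus\bar B_{1/2}$, with coefficients bounded in $C^\gamma$. By the Schauder estimates, its gradient on $\partial B_1$ tends to $0$.

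\smallskip
\emph{Step 4. Conclusion.} By Step 3, as $x\to0$,
\[
\frac{|Dw|}{\alpha\,w^{1+1/\alpha}}=1-\big(1+\tfrac1\alpha\big)h_0|x|^\alpha+o(|x|^\alpha).
\]
Put $c_1=\alpha c_0^{-1/\alpha}$. Returning to $u_k$, we find $\tau,\delta\in(0,1/2)$ such that for large $k$,
\begin{equation}\label{deficit}
|Du_k|\le(1-2\delta)\,c_1u_k^{1+1/\alpha}\quad\mbox{on }\partial B_{\tau\rho_k}.
\end{equation}
On the other hand, by \eqref{asym} there is $z_0\in(0,1)$ such that $\psi_U(z)\ge(1-\delta)c_1z^{1+1/\alpha}$ for $0<z\le z_0$. Therefore
\begin{equation}\label{psilow}
\psi_{U_\sigma}(z)\ge(1-\delta)\,c_1\sigma^{1-\beta/\alpha}z^{1+1/\alpha}\quad\mbox{whenever }0<\sigma^{-\beta}z\le z_0.
\end{equation}

Fix $k$ so large that \eqref{deficit} holds and $u_k\le z_0$ on $\partial B_{\tau\rho_k}$. The maximum $M\ge1$ of $u_k$ over $\bar B_{\tau\rho_k}$ is attained in the interior. Let $u(x)=M^{-1}u_k(M^{-1/\beta}x)$, and let $\Omega$ be the closed ball corresponding to $\bar B_{\tau\rho_k}$. Since $M\ge1$ and $\alpha>\beta$, the function $u$ still satisfies $u\le z_0$ and \eqref{deficit} on $\partial\Omega$. By \eqref{psilow},
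\[
|Du|<\psi_{U_\sigma}(u)\ \mbox{ on }\partial\Omega\ \mbox{ for all }\sigma\ge1,\qquad|Du|<\psi_{U_{\bar\sigma}}(u)\ \mbox{ in }\Omega\ \mbox{ for some large }\bar\sigma.
\]
For $1\le\sigma\le\bar\sigma$, these inequalities involve $\psi_U$ only on a compact subset of $(0,1)$, where $\psi_{V_j}\to\psi_U$ uniformly. So \eqref{bdry} holds for $V_j$ when $j$ is large. By Proposition~\ref{grad} and Lemma~\ref{rigid}, $u$ is a translate of $U$ in $\Omega$. But then $|Du|=\psi_U(u)$ on $\partial\Omega$, a contradiction.
\end{proof}

\begin{proof}[Proof of \eqref{schoen}]
By scaling we may take $R=1$. Suppose that the left side of \eqref{schoen} tends to infinity along a sequence of solutions $u_k$. Define $\nu>0$ by $\alpha/\nu=\alpha/\beta-1$, and let $x_k$ maximize $(\frac32-|x|)^\nu u_k(x)$ over $\bar B_{3/2}$. Put $M_k=u_k(x_k)$, $r_k=\frac32-|x_k|$ and $T_k=r_kM_k^{1/\beta}$. The solutions $\tilde u_k(y)=M_k^{-1}u_k(x_k+M_k^{-1/\beta}y)$ satisfy $\tilde u_k(0)=1$ and $\tilde u_k\le(1-|y|/T_k)^{-\nu}$ in $B_{T_k}$. If $m_k\le1$ is the infimum of $\tilde u_k$ over $B_{T_k}$, then
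\[
T_k^\alpha m_k\ge(r_k^\nu M_k)^{\alpha/\nu}\inf_{B_2}u_k\ge2^{-\alpha}\Big(\sup_{B_1}u_k\Big)^{\alpha/\beta-1}\inf_{B_2}u_k\to\infty.
\]
Choose $C_0\ge1$ with $2U(r)\le(C_0/r)^\alpha$ for all $r>0$, and set $R_k=C_0m_k^{-1/\alpha}\ge1$. Then $R_k/T_k\to0$, so Proposition~\ref{tail} applies to $\tilde u_k$ with $L_k=(R_kT_k)^{1/2}$. This is impossible, because $\tilde u_k\ge m_k\ge2U$ on $\partial B_{R_k}$.
\end{proof}

\begin{proof}[Proof of the classification]
Let $u$ be a positive solution in $\R^n$. Comparison with a multiple of $\Phi$ outside $B_1$ gives $\inf_{B_{2R}}u\ge cR^{-\alpha}$ for $R\ge1$, so $u$ is bounded by \eqref{schoen}. Take $x_k$ with $M_k:=u(x_k)\to\sup u$, and put $u_k(y)=M_k^{-1}u(x_k+M_k^{-1/\beta}y)$. If for every $k$ the inequality $u_k<2U$ failed somewhere in a ball $\bar B_{R_k}$, we would contradict Proposition~\ref{tail} with $L_k=k(1+R_k)$. Hence $u_k<2U$ in $\R^n$ for some $k$. So $u$ tends to $0$ at infinity and attains its supremum. After a translation and a dilation it is normalized, and \eqref{normU} applies.
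\end{proof}

\subsection{Proof of Theorem \ref{thmIsaacs}}

Let $\lambda_0=\min_{\mathcal A}\mu_1(A)$, so that $\trace A\le\bar d\lambda_0$ on $\mathcal A$. We first choose $q,\eta>0$ such that
\begin{equation}\label{param}
2q<p-1,\qquad(d-2)q<1,\qquad\bar d\lambda_0\eta<1,\qquad\lambda_0\eta(p-2q)+1+3q-p>0.
\end{equation}
It is enough to check the last inequality for $\lambda_0\eta=1/\bar d$ and $q=\min\{(p-1)/2,\,1/(d-2)\}$, and then to decrease $q$ and $\eta$ slightly. For $q=(p-1)/2$ its left side is $1/\bar d+q$, and for $q=1/(d-2)$ it is equivalent to \eqref{range}.

For $0<z\le1$, define
\[
G(z)=\frac{\eta}{p-1-2q}\big(z^{2+2q}-z^{p+1}\big),\qquad f=z^p,\qquad h=\frac{2G}{z},\qquad\kappa=qh+\eta f.
\]
In the limiting case $F=-\Delta$, $p=\frac{n+2}{n-2}$, $q=\frac1{n-2}$, $\eta=\frac1n$, the relation $|Du|^2=2G(u)$ is the one satisfied by the standard radial solution. In general,
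\[
G'=(1+q)h-\eta f,\qquad zG''=(1+q)(1+2q)h-(p+2+2q)\eta f.
\]
Given $A\in\mathcal A$ and a unit vector $e$, put $a=Ae\cdot e$ and $b=\trace A-a$, and consider
\[
E:=(G'+2\kappa)(aG'+f)-2G(aG''+f')-b\kappa^2.
\]
Substituting, and using $2Gf'=phf$, we find
\begin{multline*}
E=q\big(a(1+q)-bq\big)h^2+\big[\eta\big(a(p+2)-2bq\big)+1+3q-p\big]hf\\+\eta\big(1-(a+b)\eta\big)f^2.
\end{multline*}
We have $a\ge\lambda_0$, $b\le(d-1)a$ and $a+b\le\bar d\lambda_0$. In particular $a(1+q)-bq\ge\lambda_0(1-(d-2)q)$ and $a(p+2)-2bq\ge\lambda_0(p-2q)$. By \eqref{param}, all three coefficients are bounded below by a positive constant. Since $h+f$ is comparable to $z^{1+2q}$, we get $E\ge cz^{2+4q}$, with $c>0$ independent of $A$, $e$ and $z$.

For small $\delta>0$ and $z\in[\delta,1]$, let $E_\delta$ be obtained from $E$ by replacing $f,f'$ with $f_\delta=(z-\delta)^p$ and $f_\delta'$, and $b$ with $b/(1-\delta)$, while keeping $G$ and $\kappa$ unchanged. We have
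\[
\sup_{\delta\le z\le1}z^{-1-2q}\big(|f_\delta-f|+z|f_\delta'-f'|\big)\to0\quad\mbox{as }\delta\to0,
\]
by uniform continuity for $z$ away from $0$, and because $p>1+2q$ for $z$ near $0$. As $|G'|+\kappa+h\le Cz^{1+2q}$, it follows that $E_\delta>0$ on $[\delta,1]$ for all small $\delta$.

\begin{lem}
Let $W$ solve $W'=-\sqrt{2G(W)}$, decreasing from $1-\delta$ to $\delta$. For small $\delta$, the function $V=W-\delta$ is a barrier.
\end{lem}

\begin{proof}
Suppose that \eqref{B1} and \eqref{B2} hold with $\ep=\delta$, and call the two matrices in \eqref{B2} $M_s$ and $M_t$. Write $\psi=-V'$. Let $\varrho>0$ solve $\varrho'=\kappa(W)\varrho/\psi$, and put $w=\varrho^2/\psi$. From \eqref{B1}, with $\xi$ and $\zeta$ the multiples $\varrho(s)$ and $\varrho(t)$ of the same vector, and the Cauchy--Schwarz inequality,
\[
\varrho(t)^2Y-\varrho(s)^2X\le\frac{(\varrho(t)-\varrho(s))^2}{\ell}\,\Pi\le J\,\Pi,\qquad J:=\frac1{1-\delta}\int_s^t(\varrho')^2,
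\]
where $\Pi=I-e\otimes e$. Hence $w(t)M_t-w(s)M_s\ge[wV'']_s^t\,e\otimes e-J\Pi$. By \eqref{B2}, (H2) and \eqref{coef}, there is $A\in\mathcal A$ such that
\[
[wV^p]_s^t\le F(w(t)M_t)-F(w(s)M_s)\le-a[wV'']_s^t+bJ.
\]
Now $\psi^2=2G$, $V''=G'$ and $V^p=f_\delta$, all evaluated at $z=W$. Also $w'=w(G'+2\kappa)/\psi$ and $(\varrho')^2=w\kappa^2/\psi$. The last inequality therefore reads
\[
0\ge\int_s^t\Big(\big(w(aV''+V^p)\big)'-\frac{b}{1-\delta}(\varrho')^2\Big)=\int_s^t\frac w\psi\,E_\delta(W),
\]
which contradicts $E_\delta>0$.
\end{proof}

Suppose that $u$ is a normalized solution. Apply Proposition~\ref{grad} to $u_\sigma$, with $\sigma^\beta=1-2\delta$, and let $\delta\to0$. This gives $|Du|^2\le2G(u)$ in $\R^n$. Choose $\eta'>\eta$ with $\bar d\lambda_0\eta'<1$. As $G(1)=0$ and $G'(1)=-\eta$, we have $|Du|^2\le2\eta'(1-u)$ near the origin, and therefore $u\ge1-\eta'|x|^2/2$ there. Using this paraboloid as a test function, we obtain
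\[
1\le F(-\eta'I)\le\eta'\bar d\lambda_0<1.
\]
So there is no normalized solution, and Lemma~\ref{normal} proves the nonexistence statement.

For the optimality, consider
\[
F(M)=-\Lambda\trace M+(\Lambda-\lambda)\mu_n(M).
\]
This operator satisfies \eqref{coef} with $\mathcal A=\{\Lambda I-(\Lambda-\lambda)\xi\otimes\xi:|\xi|=1\}$. Here $d=\bar d=1+(n-1)\Lambda/\lambda$, which can be any number in $[n,\infty)$. For $p\ge(d+2)/(d-2)$, let $W$ be a positive solution of $\lambda(W''+\frac{d-1}rW')+W^p=0$ with $W'(0)=0$. Then
\begin{equation}\label{mono}
\frac{W'(r)}r=-\frac1\lambda\int_0^1\tau^{d-1}W(\tau r)^p\,d\tau
\end{equation}
is increasing, that is, $W''\ge W'/r$ (an observation used in the same way in \cite{BGL}). So $W''$ is the largest eigenvalue of the Hessian of $W(|x|)$, and this function solves \eqref{model}. \qed

\subsection{Proof of Theorem \ref{thmBreak}}

Let $p=4.99$, $\ep=10^{-3}$ and
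\[
F(M)=-\frac2{n-2}\sum_{i=1}^{n-2}\mu_i(M)-\ep\mu_{n-1}(M)-\mu_n(M).
\]
Each $\mu_i$ is nondecreasing in $M$ and their sum is the trace, so $F$ is an Isaacs operator.

Suppose that $u$ is a positive radial solution in $\R^n$. By the maximum principle it is nonincreasing in $r$. Define a radial $C^2$ function $\tilde u$, up to a constant, by $\tilde u'(r)/r=-\int_0^1\tau^{2+\ep}u(\tau r)^p\,d\tau$. As in \eqref{mono}, $\tilde u''\ge\tilde u'/r$, and hence
\[
F(D^2\tilde u)=-\tilde u''-(2+\ep)\tilde u'/r=u^p.
\]
By the maximum principle in balls, $u-\tilde u$ is constant. Thus $u$ solves the Emden--Fowler equation in dimension $3+\ep$. This is impossible, since $p<(5+\ep)/(1+\ep)$.

We construct a solution of the form $W(|x'|)$, where $x'=(x_1,\dots,x_{n-1})$. Redefine $\theta(t)=\max\{t,0\}+\ep\min\{t,0\}$, and let $W$ solve
\[
\theta(W'')+2W'/r+W^p=0,\qquad W(0)=1,\quad W'(0)=0.
\]
Near $r=0$ we take the regular solution of $\ep W''+2W'/r+W^p=0$, for which $W''(0)=-1/(2+\ep)<0$, and we continue it as long as it is positive. Then $W'<0$ for $r>0$.

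The function $k=W'/r$ is nondecreasing. Indeed, suppose that $k'<0$ on a maximal interval $(r_1,r_2)$. Since $W''=k+rk'$, we have $W''(r_1)=k(r_1)$. But $\theta(W'')=-2k-W^p$ increases on this interval, so $W''>k(r_1)>k$ there, a contradiction. The eigenvalues of the Hessian of $W(|x'|)$ are therefore, in order, $k$ repeated $n-2$ times, $\min\{W'',0\}$ and $\max\{W'',0\}$. Hence $W(|x'|)$ solves \eqref{model}, and it remains to show that $W$ never vanishes.

In the variables of \eqref{sys},
\[
\dot P=P^2-P+Q+(\ep^{-1}-1)\max\{Q-2P,0\},\qquad\dot Q=\big(2-(p-1)P\big)Q.
\]
Put $a=1/100$, $\delta=1/200$ and $c=3-\delta$, so that $p-1=2(c-1)$, and let
\[
\Gamma(P)=c(1-P)(P-a).
\]
We have $\Gamma(0.3)>0.3(2+2\ep)$, and $\Gamma(P)<2P$ for $P\ge1/2$. So the parabola $Q=\Gamma(P)$ crosses the line $Q=(2+2\ep)P$ at some $P_1\in(0.3,0.5)$. Let $\mathcal R$ be the part of the open quadrant that lies below the line for $P\le P_1$ and below the parabola for $P_1\le P<1$. The orbit of $W$ starts in $\mathcal R$, since $P\to0$ and $Q/P\to2+\ep$ as $r\to0$.

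The orbit cannot leave $\mathcal R$ through the line, because $\dot P>3P$ and $\dot Q<2Q$ there. On the parabola,
\[
\dot P\ge(1-P)\big((c-1)P-ca\big),
\]
with equality for $P\ge1/2$, while $\Gamma'>0$ for $P\le1/2$. Hence, on the parabola,
\[
\frac d{dt}\big(Q-\Gamma(P)\big)\le-c(1-P)\big[a(4P-1-3a)-\delta(1+a)(P-a)\big].
\]
The bracket is affine in $P$ and is positive at $P=0.3$ and at $P=1$. So the orbit cannot leave through the parabola either. Thus $P<1$, and $rW$ is increasing, as long as $W$ is positive. It follows that $W>0$ on $[0,\infty)$. \qed

\end{document}
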